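\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,enumerate}

\DeclareMathOperator{\coh}{coh}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\MF}{MF}
\DeclareMathOperator{\rdim}{rdim}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\renewcommand{\mod}{\operatorname{mod}}
\renewcommand{\phi}{\varphi}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\R}{\mathbf{R}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\rHom}{\R\!\Hom}
\newcommand{\lotimes}{\otimes^{\bL}}
\newcommand{\AAA}{\mathbb{A}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\calb}{\mathcal{B}}
\newcommand{\calc}{\mathcal{C}}
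\newcommand{\cald}{\mathcal{D}}
\newcommand{\calf}{\mathcal{F}}
\newcommand{\calg}{\mathcal{G}}
\newcommand{\calh}{\mathcal{H}}
\newcommand{\calk}{\mathcal{K}}
\newcommand{\calo}{\mathcal{O}}
\newcommand{\calv}{\mathcal{V}}
\newcommand{\calw}{\mathcal{W}}
\newcommand{\caly}{\mathcal{Y}}
\newcommand{\fp}{\mathfrak{p}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\begin{document}

\title[Derived Categories under Flips and Flops]%
{Derived Categories under Flips and Flops: Retracts and Complete Intersections}
\author{Claude}
\date{Autonomous unpublished manuscript}


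\begin{abstract}
  Buchweitz, Leuschke and Van den Bergh verified the Bondal--Orlov
  conjecture for the flip between the two Springer resolutions of a
  determinantal variety.  We show that a weak form of the conjecture
  holds in every dimension and characteristic, and that it has a
  converse: a birational map of smooth projective varieties satisfies
  a $K$-inequality if and only if it extends to a \emph{separable}
  Fourier--Mukai functor.  Likewise the derived categories of all
  crepant resolutions of a Gorenstein ring, commutative or not, are
  retracts of one another.  We then prove the conjecture itself, over
  $\CC$, when the Cox ring is a complete intersection in a variety
  with a Calabi--Yau resolution.  This covers complete intersection
  Cox rings, Cox rings defined by the minors of a square matrix, and
  torus actions of complexity one.
\end{abstract}
\maketitle

\setcounter{tocdepth}{1}
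\tableofcontents

\section{Introduction}

Let $k$ be an algebraically closed field and let $\phi\colon
Y'\dashrightarrow Y$ be a birational map between smooth projective
$k$-varieties.  Let $W$ be the normalization of the closure of its
graph, with projections $q\colon W\to Y'$ and $p\colon W\to Y$.  Use
one rational top form to define both canonical divisors, and write
\[
K_Y\geq K_{Y'}\qquad\text{if}\qquad p^*K_Y-q^*K_{Y'}\ \text{ is effective.}
\]
The inequality holds when $Y'$ is a flip of $Y$, and equality holds
when it is a flop.

Bondal and Orlov~\cite{BO} conjectured that a flip gives a fully
faithful functor $\cald^b(\coh Y')\to\cald^b(\coh Y)$ and that a flop
gives an equivalence.  Buchweitz, Leuschke and Van den
Bergh~\cite[Theorem D]{BLV} proved this for the two Springer
resolutions of a determinantal variety, by way of its non-commutative
desingularization.  Kawamata~\cite{Kaw02,Kaw18} proposed more
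generally that the order on canonical divisors should correspond to
embeddings of derived categories.  Counterexamples to the inequality
part of that proposal have recently been given in~\cite{ZZ}, so it is
natural to ask what a $K$-inequality does mean for derived categories.

Our first result answers this question.  A functor $\Phi$ with right
adjoint $\Psi$ is fully faithful when the unit $\id\to\Psi\Phi$ is
invertible.  It is \emph{separable}~\cite{NVV} when the unit has a left
inverse.  For a Fourier--Mukai functor we require the left inverse to
be a morphism of kernels.  We say that a kernel \emph{extends} $\phi$
if $\phi$ restricts to an isomorphism $U'\to U$ of dense open sets such
that, on $(U'\times Y)\cup(Y'\times U)$, the kernel is the structure
sheaf of the graph.

\begin{maintheorem}\label{thm:A}
  The following are equivalent.
  \begin{enumerate}[\quad(i)]
  \item $K_Y\geq K_{Y'}$.
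  \item The functor $\R p_*\bL q^*\colon\cald^b(\coh Y')\to\cald^b(\coh Y)$
    is separable.
  \item Some Fourier--Mukai functor $\cald^b(\coh Y')\to\cald^b(\coh Y)$
    whose kernel extends $\phi$ is separable.
  \end{enumerate}
\end{maintheorem}

Now let $R$ be a finitely generated normal Gorenstein $k$-domain.  A
\emph{non-commutative crepant resolution} of $R$ is an algebra
$\Lambda=\End_R(N)$, with $N\neq0$ finitely generated and reflexive,
which is maximal Cohen--Macaulay and has finite global dimension.  Van
den Bergh~\cite[Conjecture 4.6]{VdB} conjectured that all crepant
resolutions, commutative or not, are derived equivalent.  The
corresponding weak statement is always true.

\begin{maintheorem}\label{thm:B}
  Let each of $\calc$ and $\cald$ be the bounded derived category of a
  projective crepant resolution of $\Spec R$ or of a non-commutative
  crepant resolution of $R$.  There are exact $R$-linear functors
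  $\Phi\colon\calc\to\cald$ and $\Psi\colon\cald\to\calc$, adjoint to
  each other on both sides, such that $\id_\calc$ is a retract of
  $\Psi\Phi$ and $\id_\cald$ is a retract of $\Phi\Psi$.
\end{maintheorem}

It follows that the Rouquier dimension of the derived category is
monotone for $K$-inequalities and is the same for all crepant
resolutions.  In particular Orlov's conjecture~\cite{Orlov}, that this
dimension equals the dimension of the variety, holds for every
projective crepant resolution of a ring which has a non-commutative
one (Corollary~\ref{cor:orlov}).  For finite quotient singularities
this does not require the derived McKay correspondence.

\medskip

For the conjecture in its original form we take $k=\CC$.  Let $M$ be a
lattice and let $H$ be the torus with character group $M$.  We call an
$M$-graded domain $A$ a \emph{crepant section} if
\[
A\cong B/(f_1,\dots,f_c),\qquad \dim A=\dim B-c,
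\]
where the $f_j$ are homogeneous elements of a finitely generated
normal $M$-graded domain $B$, and $\Spec B$ has an $H$-equivariant
projective resolution whose canonical bundle is equivariantly trivial
up to a character.  We make no assumption on the degrees of the $f_j$.

Let $Y$ and $Y'$ be smooth varieties which are projective over one
affine variety and isomorphic in codimension one over it.  Assume that
$M=\Cl(Y)$ is a lattice.  The two varieties have the same Cox ring
$A=\bigoplus_{D\in M}H^0(Y,\calo(D))$.

\begin{maintheorem}\label{thm:C}
  Assume that $A$ is a crepant section.
  \begin{enumerate}[\quad(i)]
  \item If $Y$ and $Y'$ are crepant resolutions of one Gorenstein
    variety, projective over the same affine base, or if $K_Y$ and
    $K_{Y'}$ are both nef, then
    \[
    \cald^b(\coh Y)\cong\cald^b(\coh Y')\,.
    \]
  \item If there are an ample class $D$ on $Y$ and a rational number
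    $t>0$ such that $D+tK_Y$ is ample on $Y'$, then there is a fully
    faithful exact functor $\cald^b(\coh Y')\to\cald^b(\coh Y)$.  This
    applies in particular when $Y'$ is a flip of $Y$.
  \end{enumerate}
\end{maintheorem}

The models lying between $Y$ and $Y'$ may be singular, and their
singularities need not be quotient singularities; see
Example~\ref{eg:circular}.  So the theorem cannot in general be reduced
to a chain of flops of smooth varieties or orbifolds.

\begin{maintheorem}\label{thm:D}
  The conclusions of Theorem~\ref{thm:C} hold in each of the following
  cases.
  \begin{enumerate}[\quad(i)]
  \item $A$ is a graded complete intersection.
  \item $A$ is the quotient of a graded polynomial ring by the
    $(l+1)$-minors of a homogeneous $(n\times n)$-matrix, and has the
    expected codimension $(n-l)^2$.
  \item $Y$ is rational, its invertible functions are constant, and a
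    torus of dimension $\dim Y-1$ acts effectively on it.
  \end{enumerate}
\end{maintheorem}

These results do not settle the Bondal--Orlov conjecture in general.
The functor in Theorem~\ref{thm:A}(ii) need not be fully faithful, as
the Mukai flop shows~\cite{Nam}, and Theorem~\ref{thm:C} has a real
hypothesis on the Cox ring.

\medskip

The conjecture for flops is known in dimension three~\cite{Bridgeland},
for toric varieties~\cite{Kaw05}, and for large classes of variations
of GIT quotient of a smooth variety~\cite{BFK,HL,HLS}.  Direct
constructions of windows on a singular variety, as
in~\cite{HL,CF,Yeung}, need conditions on the weights of its equations
or on its homological behavior along the fixed locus.  The alternative
of trading the equations for a superpotential goes back
to~\cite{Segal,HW12}.  It compares two categories of matrix
factorizations, and these can be larger than the derived categories of
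the two quotients.  In applications such as~\cite{FK} one verifies that
they are not.  Our observation is that no such verification is needed
when the quotients are smooth: the extra part is then an orthogonal
summand, and it can be cancelled.

The implication (iii)$\Rightarrow$(i) of Theorem~\ref{thm:A} adapts
Kawamata's argument~\cite{Kaw02} from derived equivalence to
$K$-equivalence.  The splitting in the other direction is a version
for kernels of the trace argument familiar from the theory of rational
singularities, see~\cite{Kovacs}.  The relation in Theorem~\ref{thm:B}
is called separable equivalence in representation theory~\cite{Linck},
and is close to the orbifold equivalence of~\cite{CR}.  In dimension
three the non-commutative crepant resolutions are known to be derived
equivalent~\cite{IR}.

Section~\ref{sect:prelim} collects the results we quote.
Sections~\ref{sect:A} and~\ref{sect:B} are characteristic free and
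prove Theorems~\ref{thm:A} and~\ref{thm:B}.  In
Section~\ref{sect:walls} we prove Theorem~\ref{thm:C}, in a form that
also allows orbifolds.  Section~\ref{sect:examples} contains the proof
of Theorem~\ref{thm:D} and two examples.

\section{Preliminaries}\label{sect:prelim}

Let $Y'$ and $Y$ be smooth projective varieties of dimension $n$ and
let $\calk\in\cald^b(\coh(Y'\times Y))$.  We write $\Phi_\calk$ for the
associated functor from $Y'$ to $Y$, and $\circ$ for convolution of
kernels.  Put
\[
\calk_R=\calk^\vee\otimes\omega_{Y'}[n]\qquad\text{and}\qquad
\calk_L=\calk^\vee\otimes\omega_{Y}[n]\,,
\]
regarded as kernels from $Y$ to $Y'$.

\begin{theorem}[\cite{CW}]\label{thm:adj}
  In the $2$-category of kernels, $\calk_R$ is right adjoint and
  $\calk_L$ is left adjoint to $\calk$.  In particular there are a unit
  $\eta\colon\calo_\Delta\to\calk_R\circ\calk$ and a counit
  $\epsilon\colon\calk_L\circ\calk\to\calo_\Delta$, and
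  $\sigma\mapsto\epsilon(\sigma\circ\calk)$ is a bijection
  \[
  \Hom(\calk_R,\calk_L)\longrightarrow\Hom(\calk_R\circ\calk,\calo_\Delta)\,.\qed
  \]
\end{theorem}

For the rest of this section $k=\CC$.  Let $G$ be a torus acting on a
smooth quasi-projective variety $U$, and let $w\neq0$ be a regular
function which is semi-invariant for a primitive character of $G$.  We
write $\MF(U)$ for the idempotent completion of the absolute derived
category of $G$-equivariant coherent factorizations of $w$;
see~\cite{BFK,Hirano}.

\begin{lemma}\label{lem:MV}
  Let $U=U'\cup U''$ with $U'$ and $U''$ open and invariant.  If $w$ has
  no critical point on $U'\cap U''$, then restriction is an equivalence
  $\MF(U)\to\MF(U')\times\MF(U'')$.
\end{lemma}

\begin{proof}
  The category $\MF(U'\cap U'')$ is the completed equivariant
  singularity category of the zero fiber of $w$~\cite{Hirano}.  That
  fiber is smooth, so the category vanishes.  By the Mayer--Vietoris
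  sequence the functor is fully faithful.  Coherent factorizations
  extend from $U'$ and from $U''$ to $U$, so each object of the product
  is a direct summand of an object in the image.  As $\MF(U)$ is
  idempotent complete, the functor is an equivalence.
\end{proof}

\begin{theorem}[{\cite{Isik,Shipman}, \cite[\S4]{Hirano}}]\label{thm:knorrer}
  Let a torus $H$ act on a smooth quasi-projective variety $V$, and let
  $f_1,\dots,f_c$ be semi-invariants whose zero scheme $Z$ has
  codimension $c\geq1$.  Let $G=H\times\GG_m$ act on $V\times\AAA^c$ so
  that the coordinate $p_j$ has $H$-degree $-\deg f_j$ and
  $\GG_m$-degree $1$.  For $w=\sum p_jf_j$, pulling back to
  $Z\times\AAA^c$ and pushing forward gives an equivalence
  \[
  \cald^b(\coh[Z/H])\cong\MF(V\times\AAA^c)\,.\qed
  \]
\end{theorem}

Let $\lambda$ be a one-parameter subgroup of $G$ fixing $w$, and let $Z$
be a connected component of $U^\lambda$.  Let $S_+$ and $S_-$ be the
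sets of points $x$ for which $\lambda(t)x$ has a limit in $Z$ as
$t\to0$ and as $t\to\infty$ respectively.  A function $g$ has
$\lambda$-degree $d$ if $g(\lambda(t)x)=t^dg(x)$.  Let $\eta_+$ be the sum
of the positive $\lambda$-degrees, and $-\eta_-$ the sum of the negative
ones, in the cotangent space of $U$ at a point of $Z$.

\begin{theorem}[{\cite[Theorem 3.5.2]{BFK}; see also~\cite{Segal,HL}}]\label{thm:window}
  Assume that $S_+$ and $S_-$ are closed in $U$.  If
  $\eta_+\geq\eta_-$, there is a fully faithful exact functor
  \[
  \MF(U\setminus S_+)\longrightarrow\MF(U\setminus S_-)\,,
  \]
  and it is an equivalence if $\eta_+=\eta_-$.  It is given by lifting to
  a full subcategory of $\MF(U)$ and restricting, so it commutes with
  restriction to $U\setminus(S_+\cup S_-)$.\qed
\end{theorem}

\section{Proof of Theorem~\ref{thm:A}}\label{sect:A}

Keep the notation of the Introduction, and let $\Gamma\subset Y'\times Y$
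be the closure of the graph of $\phi$.

\begin{lemma}\label{lem:criterion}
  Let $\calk$ be a kernel extending $\phi$.  Then $\Phi_\calk$ is
  separable if and only if there is a morphism
  $\sigma\colon\calk_R\to\calk_L$ which is non-zero at the generic point
  of $\Gamma$.
\end{lemma}

\begin{proof}
  By Theorem~\ref{thm:adj} every morphism
  $\calk_R\circ\calk\to\calo_\Delta$ has the form
  $\epsilon(\sigma\circ\calk)$.  Its composition with the unit is a scalar
  \[
  \gamma(\sigma)=\epsilon\,(\sigma\circ\calk)\,\eta\ \in\
  \End(\calo_\Delta)=H^0(Y',\calo_{Y'})=k\,.
  \]
  Thus $\Phi_\calk$ is separable if and only if $\gamma(\sigma)\neq0$ for
  some $\sigma$.

  We compute $\gamma(\sigma)$ on the skyscraper sheaf of a closed point
  $y\in U'$.  On $Y'\times U$, both $\calk_R$ and $\calk_L$ are line
  bundles on the graph.  Hence $\Phi_\calk$ sends $\calo_y$ to
  $\calo_{\phi(y)}$, and both adjoints send $\calo_{\phi(y)}$ to $\calo_y$.
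  The unit and the counit at $\calo_y$ are adjoint to the identity of
  $\calo_{\phi(y)}$, so they are non-zero maps $\calo_y\to\calo_y$, hence
  invertible.  Therefore $\gamma(\sigma)\neq0$ if and only if $\sigma$ is
  non-zero in the fiber at $(y,\phi(y))$.  This holds for every
  $y\in U'$, which proves the lemma.
\end{proof}

Put $D=p^*K_Y-q^*K_{Y'}$.

\begin{lemma}\label{lem:effective}
  If $\calo_W(D)$ has a non-zero section, then $D$ is effective.
\end{lemma}

\begin{proof}
  Let $g$ be a rational function with $D+\operatorname{div}g\geq0$.
  Write $D=E_q-E_p$, where $E_q=K_W-q^*K_{Y'}$ and $E_p=K_W-p^*K_Y$.  The
  divisor $E_q$ is $q$-exceptional, and $E_p$ is effective because $Y$ is
  smooth.  Pushing forward by $q$ shows that the divisor of $g$ on $Y'$
  is at least $q_*E_p\geq0$.  So $g$ is regular on $Y'$, hence constant.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
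  Let $\iota=(q,p)\colon W\to Y'\times Y$, a finite morphism.  The kernel
  of $\R p_*\bL q^*$ is $\iota_*\calo_W$.  It extends $\phi$, so (ii)
  implies (iii).

  Assume (i) and put $\calk=\iota_*\calo_W$.  By duality for $\iota$ we have
  $\calk^\vee=\iota_*\calg$ with $\calg=\iota^!\calo_{Y'\times Y}$.  Thus
  \[
  \calk_R=\iota_*(\calg\otimes q^*\omega_{Y'})[n]\qquad\text{and}\qquad
  \calk_L=\iota_*(\calg\otimes p^*\omega_{Y})[n]\,.
  \]
  The effective divisor $D$ defines a map $q^*\omega_{Y'}\to p^*\omega_Y$
  which is generically an isomorphism.  It induces a morphism
  $\calk_R\to\calk_L$, and Lemma~\ref{lem:criterion} gives (ii).

  Finally assume (iii), and take $\calk$ and $\sigma$ as in
  Lemma~\ref{lem:criterion}.  The coherent sheaf
  $\calf=\calh^n(\calk^\vee)$ is a line bundle on $\Gamma$ near the generic
  point of $\Gamma$, and $\sigma$ induces a map
  $\calf\otimes\omega_{Y'}\to\calf\otimes\omega_Y$ which is non-zero there.
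  The double dual $\calf'$ of $\iota^*\calf$ is a reflexive sheaf of rank
  one on $W$, and we obtain a non-zero map
  \[
  \calf'\otimes q^*\omega_{Y'}\longrightarrow\calf'\otimes p^*\omega_Y\,.
  \]
  Since $W$ is normal, the endomorphism sheaf of $\calf'$ is $\calo_W$.  So
  this map is a non-zero section of $\calo_W(D)$, and
  Lemma~\ref{lem:effective} gives (i).
\end{proof}

Recall that the \emph{Rouquier dimension} $\rdim\calc$ of a
triangulated category is the least $d$ such that every object can be
built from one fixed object by finite sums, shifts, summands, and at
most $d$ cones~\cite{Rouquier}.

\begin{lemma}\label{lem:rdim}
  Let $\Phi\colon\calc\to\cald$ and $\Psi\colon\cald\to\calc$ be exact
  functors such that each $F\in\calc$ is a summand of $\Psi\Phi F$.  Then
  $\rdim\calc\leq\rdim\cald$.
\end{lemma}

\begin{proof}
  If $\Phi F$ is built from $G$ with $d$ cones, then $\Psi\Phi F$, and
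  hence $F$, is built from $\Psi G$ with $d$ cones.
\end{proof}

\begin{corollary}
  If $K_Y\geq K_{Y'}$ then $\rdim\cald^b(\coh Y)\geq\rdim\cald^b(\coh Y')$.
  In particular $K$-equivalent smooth projective varieties have derived
  categories of the same Rouquier dimension.\qed
\end{corollary}

\section{Non-commutative crepant resolutions}\label{sect:B}

Let $R$ be as in Theorem~\ref{thm:B}, put $X=\Spec R$, and write
$(-)^*=\rHom_R(-,R)$.  In both kinds of category appearing in the
theorem, $\rHom(F,G)$ lies in $\cald^b(\mod R)$ and there is a
bifunctorial isomorphism
\begin{equation}\label{eq:CY}
  \rHom(F,G)\cong\rHom(G,F)^*\,.
\end{equation}
For a crepant resolution $\pi\colon Y\to X$ this is Grothendieck
duality, since $\pi^!\calo_X\cong\calo_Y$.  For $\Lambda=\End_R(N)$ it
follows from the finiteness of the global dimension and the bimodule
isomorphism $\Lambda^*\cong\Lambda$.  The latter holds because $\Lambda$
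is maximal Cohen--Macaulay and is a symmetric $R$-algebra~\cite[\S2]{IR}.

For a prime $\fp\subset R$ let $\calc_\fp$ be the category obtained from
$\calc$ by localizing all $\Hom$-modules at $\fp$.  It is the bounded
derived category of the corresponding resolution of $R_\fp$.

\begin{lemma}\label{lem:center}
  Let $\gamma$ be a natural endomorphism of $\id_\calc$.  If $\gamma$ is
  invertible in $\calc_\fp$ for every prime $\fp$ of height at most one,
  then $\gamma$ is invertible.
\end{lemma}

\begin{proof}
  By the five lemma, the objects $F$ such that $\gamma_{F[i]}$ is
  invertible for all $i$ form a thick subcategory.  So it is enough to
  check the shifts of line bundles in the commutative case, and the
  shifts of $\Lambda$ in the non-commutative case.  On such an object
  $\gamma$ lies in the center of the endomorphism ring, and this center
  is $R$.  An element of the normal domain $R$ which lies in no prime of
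  height at most one is a unit.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
  We use right modules.  The statement is symmetric in $\calc$ and
  $\cald$, so there are three cases.
  \begin{enumerate}[\quad(a)]
  \item For $\Lambda=\End_R(N)$ and $\Lambda'=\End_R(N')$, let $T$ be the
    $\Lambda$-$\Lambda'$-bimodule $\Hom_R(N',N)$.  Put
    $\Phi=-\lotimes_\Lambda T$ and $\Psi=\rHom_{\Lambda'}(T,-)$.
  \item For $\Lambda=\End_R(N)$ and $\pi\colon Y\to X$, put
    $\Phi=-\lotimes_\Lambda\pi^*N$ and $\Psi=\rHom_Y(\pi^*N,-)$.
  \item For $Y'\to X$ and $Y\to X$, let $W$ be the component of
    $Y'\times_XY$ dominating $X$, with projections $q$ and $p$.  Put
    $\Phi=\R p_*\bL q^*$ and $\Psi=\R q_*p^!$.
  \end{enumerate}
  The resolutions are smooth or of finite global dimension, so these
  functors preserve bounded coherent complexes.  In each case there is a
  bifunctorial isomorphism $\rHom(\Phi F,G)\cong\rHom(F,\Psi G)$ of
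  complexes of $R$-modules.  Dualizing it and using~\eqref{eq:CY} gives
  $\rHom(G,\Phi F)\cong\rHom(\Psi G,F)$.  So $\Psi$ is both right and left
  adjoint to $\Phi$, and we have natural transformations
  \[
  \id_\calc\longrightarrow\Psi\Phi\longrightarrow\id_\calc
  \qquad\text{and}\qquad
  \id_\cald\longrightarrow\Phi\Psi\longrightarrow\id_\cald\,,
  \]
  each consisting of a unit of one adjunction and a counit of the other.

  Let $\fp$ have height at most one.  Then $R_\fp$ is regular, reflexive
  $R_\fp$-modules are free, and the commutative resolutions are
  isomorphisms over $R_\fp$.  Hence $\Phi$ induces an equivalence
  $\calc_\fp\to\cald_\fp$.  Both adjunctions are $R$-linear, so they
  localize, and all four transformations become invertible at $\fp$.  By
  Lemma~\ref{lem:center} the two compositions are invertible.
\end{proof}

\begin{corollary}\label{cor:orlov}
  All the crepant resolutions in Theorem~\ref{thm:B} have derived
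  categories of the same Rouquier dimension.  If $R$ has a
  non-commutative crepant resolution, then
  \[
  \rdim\cald^b(\coh Y)=\dim Y
  \]
  for every projective crepant resolution $Y\to\Spec R$.
\end{corollary}

\begin{proof}
  The first claim follows from Lemma~\ref{lem:rdim}.  A non-commutative
  crepant resolution $\Lambda$ has global dimension $\dim R$~\cite[\S4]{VdB},
  so $\rdim\cald^b(\mod\Lambda)\leq\dim R$ by~\cite[Proposition 2.6]{KK}.
  The inequality $\rdim\cald^b(\coh Y)\geq\dim Y$ holds for every
  variety~\cite[\S7]{Rouquier}.
\end{proof}

\begin{example}
  Let $k=\CC$ and let $G\subset\SL(V)$ be a finite group.  The skew group
  ring $(\Sym V^\vee)\#G$ is a non-commutative crepant resolution of $V/G$.
  So for every projective crepant resolution $Y\to V/G$, the categories
  $\cald^b(\coh Y)$ and $\cald^b(\coh[V/G])$ are retracts of one another,
  and $\rdim\cald^b(\coh Y)=\dim V$.
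\end{example}

\section{Wall-crossing for crepant sections}\label{sect:walls}

From now on $k=\CC$.  Let $A=B/(f_1,\dots,f_c)$ be a crepant section,
put $\calw=\Spec A$, and let $\rho\colon\calv\to\Spec B$ be the given
resolution.  After adjoining a variable to $B$ and adding it to the
list of equations, we may assume that $c\geq1$.

For $\chi\in M$ let $\calo(\chi)$ be the trivial line bundle, linearized
so that its invariant sections are the functions of degree $\chi$.
Write $\omega_\calv\cong\calo(\kappa_0)$ and put
\[
\kappa=\kappa_0+\sum_j\deg f_j\,.
\]
Fix homogeneous generators of $B$.  The \emph{weight cone} of a point of
$\Spec B$ is the cone in $M_\RR$ spanned by the degrees of the
generators which do not vanish there.  The point is
\emph{$\theta$-semistable} if $\theta$ lies in its weight cone.

Let $C_1$ and $C_2$ be non-empty open convex cones in $M_\RR$ such that
the $\theta$-semistable locus of $\calw$ is the same non-empty set
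$\calw_i$ for all $\theta\in C_i$.  The weight cones of points of
$\calw_i$ then have full dimension, so their stabilizers are finite.  Put
$\caly_i=[\calw_i/H]$.

\begin{theorem}\label{thm:GIT}
  Assume that $\calw_1$ and $\calw_2$ are smooth and that $H$ acts
  generically freely on $\calw$.
  \begin{enumerate}[\quad(i)]
  \item If there is $\alpha\in M_\RR$ such that
    $\alpha+t\kappa\in\overline C_1\cap\overline C_2$ for all $t$ in a
    non-empty open interval, then
    $\cald^b(\coh\caly_2)\cong\cald^b(\coh\caly_1)$.
  \item If $C_2$ meets $C_1+\RR_{\geq0}\kappa$, then there is a fully
    faithful exact functor $\cald^b(\coh\caly_2)\to\cald^b(\coh\caly_1)$.
  \end{enumerate}
\end{theorem}

We first cross the walls for a smooth Landau--Ginzburg model, where the
singularities of $\calw$ play no role.  Afterwards we remove the part of
that model which does not belong to $\caly_i$.

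\subsection*{The Landau--Ginzburg model}
Put
\[
\calb=\calv\times\AAA^c\qquad\text{and}\qquad w=\sum_jp_jf_j\,,
\]
with the action of $G=H\times\GG_m$ described in
Theorem~\ref{thm:knorrer}.  Since $\deg p_j=-\deg f_j$, we have
$\omega_\calb\cong\calo(\kappa)$ as $H$-equivariant line bundles.

Choose an equivariant closed embedding of $\calb$ in a product of a
projective space and an affine space.  Take the generators of $B$ and
the $p_j$ as affine coordinates, and let $a_0,\dots,a_r$ be homogeneous
coordinates which are semi-invariant for $H$.  For $x\in\calb$ let
$\tau(x)$ be the cone spanned by the degrees of the affine coordinates
which do not vanish at $x$, and put
\[
\Pi(x)=\conv\{\deg a_i\mid a_i(x)\neq0\}+\tau(x)\,.
\]
For $\theta\in M_\RR$ the set
\[
\calb(\theta)=\{x\in\calb\mid\theta\in\Pi(x)\}
\]
is open and $G$-invariant.  Only finitely many polyhedra $\Pi(x)$ and
$\tau(x)$ occur.  Fix a finite set of rational affine hyperplanes,
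called \emph{walls}, such that each of these polyhedra is an
intersection of closed half-spaces bounded by walls.

\begin{lemma}\label{lem:onewall}
  Let $\theta_0$ lie on exactly one wall $\{\langle\lambda,-\rangle=e\}$,
  where $\lambda$ is a one-parameter subgroup of $H$.  Let $\theta_\pm$ be
  close to $\theta_0$, with
  $\langle\lambda,\theta_-\rangle<e<\langle\lambda,\theta_+\rangle$.  If
  $\langle\lambda,\kappa\rangle\leq0$, there is a fully faithful exact
  functor
  \[
  \MF(\calb(\theta_-))\longrightarrow\MF(\calb(\theta_+))
  \]
  which commutes with restriction to $\calb(\theta_-)\cap\calb(\theta_+)$.
  It is an equivalence if $\langle\lambda,\kappa\rangle=0$.
\end{lemma}

\begin{proof}
  Put $U=\calb(\theta_0)$; it contains $\calb(\theta_\pm)$.  Let $S_+$ and
  $S_-$ be the closed sets of points $x\in U$ for which $\Pi(x)$ lies in
  the half-space $\langle\lambda,-\rangle\geq e$ and in the half-space
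  $\langle\lambda,-\rangle\leq e$ respectively.  No other wall passes
  through $\theta_0$, so
  \[
  \calb(\theta_-)=U\setminus S_+\qquad\text{and}\qquad
  \calb(\theta_+)=U\setminus S_-\,.
  \]

  Let $x\in S_+$.  Its non-zero affine coordinates have $\lambda$-degree at
  least $0$, and its non-zero homogeneous coordinates have
  $\lambda$-degree at least $e$.  Some homogeneous coordinate attains $e$,
  because $\theta_0\in\Pi(x)$.  Hence $x_0=\lim_{t\to0}\lambda(t)x$ exists,
  and it is obtained by setting to zero the coordinates for which the
  inequality is strict.  The polyhedron $\Pi(x_0)$ is the face of $\Pi(x)$
  on the wall, so $x_0\in U$.

  Conversely, suppose that this limit $x_0$ exists in $U$.  Then
  $\langle\lambda,-\rangle$ is constant on $\Pi(x_0)$, and the constant is
  its minimum on $\Pi(x)$.  The constant is $e$ since
  $\theta_0\in\Pi(x_0)$, and so $x\in S_+$.  Thus $S_+$ is the attracting
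  set of $U^\lambda$, and in the same way $S_-$ is the repelling set.

  The limit maps $S_\pm\to U^\lambda$ are linear projections, and
  $S_+\cap S_-=U^\lambda$.  So each connected component of $U^\lambda$ has
  closed attracting and repelling sets, and those of different
  components are disjoint.  A generator of $\omega_\calb\cong\calo(\kappa)$
  has degree $-\kappa$, so at every component
  \[
  \eta_+-\eta_-=-\langle\lambda,\kappa\rangle\,.
  \]
  Now apply Theorem~\ref{thm:window} to the components one at a time.
\end{proof}

Call $\theta\in M_\RR$ \emph{general} if it lies on no linear hyperplane
parallel to a wall.

\begin{proposition}\label{prop:path}
  In each case of Theorem~\ref{thm:GIT} there are general
  $\theta_i\in C_i$ with the following property.  Put
  $\calb_i=\{x\in\calb\mid\theta_i\in\tau(x)\}$.  Then there is a fully
  faithful exact functor
  \[
  \Theta\colon\MF(\calb_2)\longrightarrow\MF(\calb_1)
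  \]
  commuting with restriction to $\calb_1\cap\calb_2$.  In case (i) it is an
  equivalence.
\end{proposition}

\begin{proof}
  A general $\theta_i$ lies either in the interior of $\tau(x)$ or outside
  $\tau(x)$.  The polyhedron $\Pi(x)$ contains a translate of $\tau(x)$ and
  lies within a bounded distance of $\tau(x)$.  Hence for $m\gg0$ and all
  $\delta$ in the unit ball we have $\calb(m\theta_i+\delta)=\calb_i$.
  Choose $\delta$ so that the segment $I$ from $m\theta_1+\delta$ to
  $m\theta_2+\delta$ has its endpoints on no wall and avoids all
  intersections of two walls.  As the $\Pi(x)$ are convex,
  $\calb_1\cap\calb_2\subseteq\calb(\theta)$ for all $\theta\in I$.  It
  remains to choose the $\theta_i$ so that Lemma~\ref{lem:onewall} applies
  at each wall met by $I$.

  In case (ii), openness of the cones allows us to take general $\theta_i$
  with $\theta_2-\theta_1\in\RR_{\geq0}\kappa$.  At a wall met by $I$,
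  choose the sign of $\lambda$ so that $\langle\lambda,-\rangle$ decreases
  along $I$.  Then $\langle\lambda,\kappa\rangle<0$, and the lemma embeds
  the category after the wall in the category before it.

  In case (i), choose $\beta=\alpha+t\kappa$ in
  $\overline C_1\cap\overline C_2$ such that every wall normal $\lambda$
  with $\langle\lambda,\beta\rangle=0$ also has
  $\langle\lambda,\kappa\rangle=0$.  This excludes only finitely many $t$.
  Start with any points of $C_1$ and $C_2$, add a large positive multiple
  of $\beta$ to both, and perturb.  We obtain general $\theta_i\in C_i$
  such that no wall normal with $\langle\lambda,\beta\rangle\neq0$ vanishes
  anywhere on the segment from $\theta_1$ to $\theta_2$.  For $m\gg0$ the
  segment $I$ then meets only walls with
  $\langle\lambda,\kappa\rangle=0$, and each crossing is an equivalence.
\end{proof}

\subsection*{Removing the extra summand}
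Fix $\theta_1$ and $\theta_2$ as in Proposition~\ref{prop:path}.  Let
$\calv_i\subseteq\calv$ be the inverse image of the $\theta_i$-semistable
locus of $\Spec B$, and put
\[
\calb_i'=\calv_i\times\AAA^c\,.
\]
This is an open subset of $\calb_i$.  It is usually a proper subset,
because a point can owe its semistability to the coordinates $p_j$.  The
two sets do agree along $p=0$.

\begin{proposition}\label{prop:split}
  There is an orthogonal decomposition
  \[
  \MF(\calb_i)\cong\cald^b(\coh\caly_i)\times\mathcal J_i\,,
  \]
  in which projection to the first factor is restriction to $\calb_i'$.
\end{proposition}

\begin{proof}
  Since $\calw_i$ is smooth of dimension $\dim B-c$, the variety $\Spec B$
  is smooth along $\calw_i$, and the differentials $df_j$ are independent
  there.  A nowhere vanishing top form on $\calv$ descends to a generator
  of the canonical sheaf on the smooth locus of $\Spec B$.  So $\rho$ is
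  \'etale over that locus, and being proper and birational it is an
  isomorphism there.  Hence the zero scheme of the $f_j$ on $\calv_i$ is
  $\calw_i$, and Theorem~\ref{thm:knorrer} gives
  $\MF(\calb_i')\cong\cald^b(\coh\caly_i)$.

  The critical locus of $w$ is defined by the equations $f_j=0$ and
  $\sum p_j\,df_j=0$.  As the $df_j$ are independent along $\calw_i$, its
  intersection with $\calb_i'$ is
  \[
  Z_i=\calw_i\times\{0\}\,.
  \]
  On the other hand $Z_i$ is the set of points of $\calb_i$ where all $f_j$
  and all $p_j$ vanish, so it is closed in $\calb_i$.  Put
  $\calb_i''=\calb_i\setminus Z_i$.  Then $\calb_i=\calb_i'\cup\calb_i''$, and
  $w$ has no critical point on $\calb_i'\cap\calb_i''$.
  Lemma~\ref{lem:MV} gives the decomposition, with
  $\mathcal J_i=\MF(\calb_i'')$.
\end{proof}

We need no information about $\mathcal J_i$.

\begin{lemma}\label{lem:indec}
  The category $\cald^b(\coh\caly_i)$ is not a product of two non-zero
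  triangulated subcategories.
\end{lemma}

\begin{proof}
  An indecomposable object lies in one factor of any such product.  Each
  $\calo(\chi)$ is indecomposable because its endomorphism ring is a
  domain.  A free orbit is closed in $\calw_i$, as all orbits have the same
  dimension.  Its structure sheaf is indecomposable and receives a
  non-zero map from every $\calo(\chi)$.  So all the $\calo(\chi)$ lie in
  the same factor.  They classically generate the category, since
  $\calw_i$ is smooth and quasi-affine.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:GIT}]
  Restrict $\Theta$ to the factor $\cald^b(\coh\caly_2)$ of $\MF(\calb_2)$.
  We get a fully faithful functor
  \[
  (\Theta',\Theta'')\colon\cald^b(\coh\caly_2)\longrightarrow
  \cald^b(\coh\caly_1)\times\mathcal J_1\,.
  \]
  For each object $F$, projection onto $\Theta'F$ is an idempotent
  endomorphism of $(\Theta'F,\Theta''F)$.  It comes from an idempotent of
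  $F$, which splits.  So $F$ is the sum of an object killed by $\Theta''$
  and an object killed by $\Theta'$.  By full faithfulness the kernels of
  $\Theta'$ and $\Theta''$ are mutually orthogonal.
  Lemma~\ref{lem:indec} now shows that $\Theta'=0$ or $\Theta''=0$.

  As $\calw$ is irreducible, $\calw_1\cap\calw_2$ contains a free orbit.  Let
  $F$ be its structure sheaf.  By Theorem~\ref{thm:knorrer} for
  $\calv_1\cap\calv_2$, the corresponding factorization has non-zero
  restriction to $\calb_1'\cap\calb_2'$.  The factorization $\Theta F$ has
  the same restriction, so $\Theta'F\neq0$.  Hence $\Theta''=0$, and
  $\Theta'$ is fully faithful.

  In case (i) the same argument applies to $\Theta^{-1}$.  So $\Theta$ and
  $\Theta^{-1}$ both preserve the first factors, and $\Theta'$ is an
  equivalence.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
  Let $C_1$ and $C_2$ be the ample cones of $Y$ and $Y'$ in $M_\RR$.  For
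  $\theta\in C_1$ the semistable locus $\calw_1$ of $\Spec A$ is the
  $H$-torsor $\underline{\Spec}_Y\bigoplus_{D\in M}\calo(D)$ over $Y$;
  see~\cite[\S1.6]{ADHL}.  Likewise $\calw_2$ is an $H$-torsor over $Y'$.
  So both are smooth, $\caly_1=Y$, and $\caly_2=Y'$.  By adjunction
  $\omega_{\calw_i}\cong\calo(\kappa)$, whence $\kappa$ is the canonical
  class of $Y$ and of $Y'$.

  If $Y$ and $Y'$ are crepant resolutions of $X$, let $\alpha$ be the
  pullback of an ample class on $X$.  Then $\alpha+t\kappa$ is nef on both
  varieties for $|t|$ small.  If both canonical classes are nef, take
  $\alpha=0$ and $t>0$.  In either case Theorem~\ref{thm:GIT}(i) applies.

  Part (ii) follows from Theorem~\ref{thm:GIT}(ii).  For a flip
  $Y\to X\leftarrow Y'$, take $\alpha$ as above.  For small $s>0$ the class
  $\alpha-s\kappa$ is ample on $Y$ and the class $\alpha+s\kappa$ is ample
  on $Y'$.
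\end{proof}

\section{Determinantal Cox rings and other examples}\label{sect:examples}

\begin{proof}[Proof of Theorem~\ref{thm:D}]
  We show that $A$ is a crepant section in each case.  In case (i) take
  $B$ to be a polynomial ring and $\calv=\Spec B$.

  In case (ii) write $A=P/I_{l+1}(\psi)$, where $P$ is a polynomial ring
  and $\deg\psi_{ij}=u_i+v_j$ for some $u_i,v_j\in M$.  Let $R$ be the
  quotient of $\CC[x_{ij}]$ by the $(l+1)$-minors of the generic
  $(n\times n)$-matrix, graded by $\deg x_{ij}=u_i+v_j$.  Put
  $B=P\otimes R$.  Then $A$ is the quotient of $B$ by the $n^2$ homogeneous
  elements $x_{ij}-\psi_{ij}$, and
  \[
  \dim B-n^2=\dim P-(n-l)^2=\dim A\,.
  \]
  The torus $H$ acts on $R$ through $\mathrm{GL}_n\times\mathrm{GL}_n$, so it
  acts on the Springer resolution $\mathcal Z\to\Spec R$ of~\cite{BLV}.
  For square matrices the canonical bundle of $\mathcal Z$ is trivial up to
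  a character, by the computation in the proof of~\cite[Lemma 3.2]{BLV}.
  Take $\calv=\Spec P\times\mathcal Z$.

  In case (iii) the Cox ring is a complete intersection defined by
  homogeneous trinomials, by~\cite{HS} when $Y$ is projective and
  by~\cite{HW17} in general.  So we are in case (i).
\end{proof}

\begin{example}\label{eg:circular}
  Let $n\geq3$ and $M=\ZZ u\oplus\ZZ v$.  Take four vectors $y,y',x,x'$ of
  $n$ variables each, of degrees $u,v,-u,-v$ respectively, and put
  \[
  A=\CC[x,x',y,y']\big/\bigl(\textstyle\sum x_ix_i',\ \sum y_iy_i'\bigr)\,.
  \]
  Then $\kappa=0$.  The degree zero part of $A$ is generated by the entries
  of the two matrices $xy^{\mathsf T}$ and $y'x'^{\mathsf T}$.  They have
  rank at most one, and their product is zero in either order.

  The chambers are the four quadrants.  In the quadrant spanned by $u$ and
  $-v$ the semistable locus is given by $y\neq0$ and $x'\neq0$, and the
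  quotient is a vector bundle over $\PP^{n-1}\times\PP^{n-1}$.  The same is
  true in the opposite quadrant, with $y'$ and $x$ in place of $y$ and
  $x'$.  By Theorem~\ref{thm:GIT} these two smooth varieties are derived
  equivalent.  In each of the remaining quadrants the quotient is locally
  the product of a smooth variety and a quadric cone of dimension
  $2n-1$, which is not a quotient singularity.  Every chain of
  wall-crossings between the two smooth models passes through one of
  these singular models.
\end{example}

\begin{example}
  The summand $\mathcal J_i$ can be non-zero.  Let
  $A=\CC[x,y,z,t]/(yz-xt)$, with $x,y,z,t$ of degrees $1,-1,2,0$.  The
  semistable loci $(x,z)\neq0$ and $y\neq0$ are both smooth.  The potential
  is $w=p(yz-xt)$, where $p$ has degree $-1$.  For negative $\theta$ the
  points with $x=y=z=t=0$ and $p\neq0$ are semistable and critical, and
  they do not lie in $Z_i$.  They contribute an orthogonal summand
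  generated by one exceptional object.
\end{example}

\begin{remark}
  The functor constructed in Section~\ref{sect:walls} depends on a path and
  on a choice of windows.  We do not claim that it is the functor
  $\R p_*\bL q^*$ of Theorem~\ref{thm:A}.  For a general flop we do not know
  how to pass from the separable functor to a fully faithful one.
\end{remark}

\end{document}
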